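# Brauer–Manin obstructions on open covers determine rational points over every number field

Claude

*Autonomous unpublished manuscript*

**Abstract.** Corwin and Schlank conjectured that every variety over a number field can be cut into finitely many pieces on which finite abelian descent detects exactly the rational points. This was known for totally real and imaginary quadratic fields. We prove it for all number fields, with an explicit open cover, and allowing any finite set of places to be ignored. The method also proves the Harari–Voloch conjecture for all sufficiently small open subsets of the projective line, and extends Stix's theorem on birationally adelic Galois sections to all number fields. Finally, over every number field it gives curves with rational points that satisfy Stoll's conjecture and the birational section conjecture.

## 1. Introduction

### 1.1. The problem and previous results

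Let $k$ be a number field. A *variety* is a separated $k$-scheme of finite type. Poonen [P] showed that even the étale Brauer–Manin obstruction can fail to detect that a variety has no rational point. Corwin and Schlank proposed applying obstructions locally for the Zariski topology.

**Conjecture** ([CS, Conjecture 3.4]). *Every $k$-variety has a finite open cover or stratification $\{X_j\}$ such that, for each $j$, the projection of the finite abelian descent set $X_j(\mathbf A_k)^{\text{f-ab}}$ to the finite adelic points is $X_j(k)$.*

The best previous results on this problem and its relatives are the following.

- The conjecture holds for totally real and imaginary quadratic $k$ [CS, Theorem 3.3]. The cases of $\mathbf Q$ and imaginary quadratic fields are essentially due to Liu and Xu [LX]. For general $k$, weaker statements were known assuming the section conjecture or the Harari–Voloch conjecture [CS, Theorem 3.5 and Proposition 7.3]; see also [B+].
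- The Harari–Voloch conjecture [HV, Conjecture 2] predicts that Brauer–Manin conditions away from $S$ cut out the $S$-integral points on any hyperbolic open subset of $\mathbf P^1$. Liu and Xu proved it over global function fields. They also proved it over $\mathbf Q$, with $S=\{\infty\}$ and at least two closed points removed.
- Stix [Sti, Theorem A] proved that non-cuspidal birationally adelic sections come from rational points, again for totally real or imaginary quadratic $k$. The related results of Hoshi [Ho] and Steklov [Ste] also concern fields in this class.

The unconditional results of Liu–Xu, Corwin–Schlank and Stix over number fields rest on a nontrivial $k$-torus with finitely many integral points. By the unit theorem for tori, such a torus exists only if $k$ is totally real or imaginary quadratic.

### 1.2. New results

Throughout, $S$ is a finite set of places of $k$ containing the set $S_\infty$ of archimedean places. Let $\mathbf A_k^S$ be the ring of adeles without components in $S$. We consider two subsets of $X(\mathbf A_k^S)$.

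- $X(\mathbf A_k^S)^{\rm ab}$ consists of the $x$ such that, for every finite commutative $k$-group $M$ and every $\xi\in H^1(X,M)$, the family $(\xi(x_v))_{v\notin S}$ comes from $H^1(k,M)$.
- $X(\mathbf A_k^S)^{B}$ consists of the $x$ such that $\sum_{v\notin S}\operatorname{inv}_v\alpha(x_v)=0$ for all $\alpha$ in the kernel of $\operatorname{Br}_1X\to\prod_{v\in S}\operatorname{Br}X_{k_v}$.

These sets contain the projections of $X(\mathbf A_k)^{\text{f-ab}}$ and $X(\mathbf A_k)^{\rm Br}$, respectively. We say that $X$ satisfies $\mathrm{VSA}(S)$, or *very strong approximation off $S$*, if
$$X(k)=X(\mathbf A_k^S)^{\rm ab}=X(\mathbf A_k^S)^{B}.$$
This implies the property of the same name in [CS] and [LX].

**Theorem A.** *Let $X$ be a variety over any number field $k$, and let $S$ be as above.*

1. *$X$ has a finite cover by affine open subsets satisfying $\mathrm{VSA}(S)$.*
2. *If $X$ is quasi-projective, it has a dense open subset $W$ that satisfies $\mathrm{VSA}(S)$ and has $W(k)=X(k)$.*

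The case $S=S_\infty$ of part 1 proves the conjecture above. In particular, a variety without rational points always has a finite open cover whose members have empty Brauer–Manin sets.

**Theorem B.** *Let $U$ be the complement in $\mathbf P^1_k$ of a finite set $\Pi$ of closed points.*

1. *If $|\Pi|>[k:\mathbf Q]$, then $U$ satisfies $\mathrm{VSA}(S_\infty)$. If $k$ contains an imaginary quadratic field, then $|\Pi|>[k:\mathbf Q]/2$ suffices.*
2. *Let $F\subset k$ be a totally real subfield, for example $\mathbf Q$, and put $d=[k:F]$. Let $\Delta\in F$ be a non-square in $F_u$ for every place $u$ below a place of $S$. If $\Pi$ contains the zeros of*
$$\prod_{a\in\mathbf Z,\ |a|<d}\bigl((t-a)^2-\Delta\bigr),$$
*then $U$ satisfies $\mathrm{VSA}(S)$.*

Harari and Voloch use the Brauer classes that are constant at the places of $S$, and these include ours. So for every pair $(k,S)$, part 2 proves their conjecture for all hyperbolic curves contained in one explicit open subset of $\mathbf P^1_k$.

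The terminology on sections in the next two theorems is recalled in §6.

**Theorem C.** *Let $X$ be a hyperbolic curve over any number field $k$. Every non-cuspidal birationally adelic section of $\pi_1(X)\to\operatorname{Gal}_k$ comes from a point of $X(k)$.*

Call a curve *nice* if it is smooth, projective and geometrically connected. Stoll conjectured that $C(k)=C(\mathbf A_k)^{\text{f-ab}}_\bullet$ for nice curves of genus at least $2$. The bullet means that archimedean points are replaced by connected components. He proved this when $C$ maps non-constantly to an abelian variety with finite Mordell–Weil and Tate–Shafarevich groups over $k$ [Sto, Theorem 8.6]. To our knowledge, such abelian varieties are not known to exist over a general number field. We need one only over $\mathbf Q$.

**Theorem D.** *For every $d\ge1$ there is a nice curve $C/\mathbf Q$ of genus at least $2$, with $C(\mathbf Q)\ne\emptyset$, having the following property. Let $[k:\mathbf Q]\le d$, and let $C'$ be a nice $k$-curve with a non-constant morphism to $C_k$. Then:*

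1. *$C'(k)=C'(\mathbf A_k)^{\text{f-ab}}_\bullet$;*
2. *every Selmer section of $\pi_1(C')\to\operatorname{Gal}_k$ comes from a rational point;*
3. *the birational section conjecture holds for $C'$.*

The $p$-adic section conjecture, announced in [O], would upgrade part 2 to Grothendieck's full section conjecture for these curves. We do not use that result.

We do not prove the sharper prediction of [CS, §7] that the three punctures $0,1,\infty$ always suffice. Theorem B gives it for all quadratic fields and for quartic fields containing an imaginary quadratic field.

### 1.3. The method

Our method resembles an idea of Gambardella and Linh [GL, Propositions 4.6 and 4.8], developed there for geometric global fields. They map a variety to a torus $T$ by its units and express descent conditions as *divisibility in the adelic class group* $T(\mathbf A)/T(k)$. Divisibility is then carried along homomorphisms of class groups. We make a similar translation for quasi-trivial tori over number fields and carry divisibility along norm maps, which change the ground field.

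Here is the simplest case. Let $d=[k:\mathbf Q]$, and let $x$ be a finite adelic point of $\mathbf A^1\smallsetminus\{1,\dots,d\}$ that survives descent. Each idele $a-x$, for $1\le a\le d$, has divisible class, and hence so does its norm to $\mathbf Q$. A finite idele of $\mathbf Q$ with divisible class is rational. Thus the monic polynomial $\mathrm N_{k/\mathbf Q}(z-x)$, of degree $d$, takes rational values at $d$ integers, so it has rational coefficients. Every $x_v$ is a root of this one polynomial, and Kummer theory then shows that $x\in k$.

The pigeonhole argument in §4 is the one familiar from Runge's method; compare [Le]. Taking traces to a rank zero abelian variety over $\mathbf Q$, as in §7, follows Kamienny's approach to torsion points [Ka].

## 2. Divisible idele classes

For a finite extension $L/k$, we also write $S$ for the set of places of $L$ above $S$. Put
$$I_L^S=(\mathbf A_L^S)^\times,\qquad \mathcal D_L^S=\bigcap_{n\ge1}L^\times\,(I_L^S)^n .$$
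For a finite étale $k$-algebra $L$, take the product over its factors. Thus $\mathcal D_L^S/L^\times$ is the group of infinitely divisible adelic classes of the quasi-trivial torus $R_{L/k}\mathbf G_m$.

Any homomorphism of idele groups that preserves principal ideles preserves $\mathcal D$. This applies to norms, and to the projections obtained by enlarging $S$.

The next lemma is classical; compare [Sti, §2.3] and [CS, Lemma 5.1].

**Lemma 2.1.** *Let $L$ be a finite extension of $k$, and let $t\in I_L^S$. The following are equivalent.*

1. *$t\in\mathcal D_L^S$.*
2. *Every continuous character of finite order of $I_L^S/L^\times$ kills $t$.*
3. *$t\in L^\times\cdot\overline{\mathcal O_{L,S}^\times}$, where the bar denotes closure in $I_L^S$.*

*Proof.* Clearly (1) implies (2). Put $\Gamma=\mathcal O_{L,S}^\times$ and $K_0=\prod_{w\notin S}\mathcal O_w^\times$.

Assume (2). For each open subgroup $K\subset K_0$, the group $I_L^S/L^\times K$ is finite, so $t\in L^\times K$. After multiplying by an element of $L^\times$, we may assume $t\in K_0$. Then $t\in L^\times K\cap K_0=\Gamma K$ for every $K$, so $t\in\overline\Gamma$. This is (3).

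Finally, $\Gamma\cdot(\overline\Gamma)^n$ is a finite union of cosets of the compact group $(\overline\Gamma)^n$. It is therefore closed, and so equals $\overline\Gamma$. Hence (3) implies (1). ∎

Let $X(\mathbf A_k^S)^{\rm div}$ be the set of $x\in X(\mathbf A_k^S)$ such that $f(x)\in\mathcal D_L^S$ for every finite étale $k$-algebra $L$ and every $f\in\mathcal O(X_L)^\times$. This set contains $X(k)$ and is functorial in $X$.

**Lemma 2.2.** *Both $X(\mathbf A_k^S)^{\rm ab}$ and $X(\mathbf A_k^S)^B$ are contained in $X(\mathbf A_k^S)^{\rm div}$.*

*Proof.* Let $f\in\mathcal O(X_L)^\times$. We may assume that $L$ is a field.

Suppose $x\in X(\mathbf A_k^S)^{\rm ab}$. View $f$ as a morphism to $Q=R_{L/k}\mathbf G_m$, and pull back the $Q[n]$-torsor $[n]\colon Q\to Q$. By Hilbert 90, $H^1(k,Q[n])=L^\times/L^{\times n}$, and similarly over each $k_v$. So $f(x)=ab^n$ with $a\in L^\times$ and $b\in\prod_{w\notin S}L_w^\times$. Since $b^n$ is an idele, so is $b$. As $n$ is arbitrary, $f(x)\in\mathcal D_L^S$.

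Suppose $x\in X(\mathbf A_k^S)^B$. By class field theory, a character as in Lemma 2.1(2) is an element $\chi\in H^1(L,\mathbf Q/\mathbf Z)=H^2(L,\mathbf Z)$ that is trivial at every place above $S$. The class
$$\alpha=\operatorname{cor}_{X_L/X}(\chi\cup f)\in\operatorname{Br}X$$
vanishes over $\bar k$, and over $k_v$ for $v\in S$. Corestriction preserves local invariants, so
$$\chi(f(x))=\sum_{v\notin S}\operatorname{inv}_v\alpha(x_v)=0.$$
Now apply Lemma 2.1. ∎

Call $X$ *$S$-rigid* if $X(\mathbf A_k^S)^{\rm div}=X(k)$. By Lemma 2.2, this implies $\mathrm{VSA}(S)$. We shall prove Theorems A and B with this stronger property.

By functoriality, finite products of $S$-rigid varieties are $S$-rigid. So are their locally closed subschemes, because a $k$-point that lies in a subscheme after extension to $k_v$ already lies in it.

An adelic point $x$ has *finite support* if there is a finite closed subscheme $Z\subset X$ with $x_v\in Z(k_v)$ for all but finitely many $v$. The next lemma is a form of the analogue for tori, due to Liu–Xu and Sun (see [LX]), of a theorem of Stoll. We include a proof.

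**Lemma 2.3.** *Let $L$ be a finite extension of $k$, let $t\in\mathcal D_L^S$, and let $z_1,\dots,z_r\in L^\times$. If $t_w\in\{z_1,\dots,z_r\}$ for almost all $w$, then $t\in L^\times$.*

*Proof.* Put $\Gamma_0=\mathcal O_{L,S}^\times$. By Lemma 2.1, after rescaling $t$ and the $z_i$ we may assume that $t$ is the image of an element $\tau$ of the profinite completion $\widehat{\Gamma_0}$.

Choose a finite set $S'\supset S$ such that $\Gamma=\mathcal O_{L,S'}^\times$ contains every $z_i$. The quotient $\Gamma/\Gamma_0$ is free, so $\widehat{\Gamma_0}\subset\widehat\Gamma$ and $\widehat{\Gamma_0}\cap\Gamma=\Gamma_0$. If some $\tau/z_i$ is torsion, it lies in $\Gamma$. Then $\tau\in\Gamma_0$ and we are done.

Suppose that no $\tau/z_i$ is torsion. Let $m$ be the number of roots of unity in $L$. Choose $n$ such that
$$(\tau/z_i)^{m\cdot r!}\notin\widehat\Gamma^{\,n}\quad\text{for all }i.$$
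Choose $b_i\in\Gamma$ congruent to $\tau/z_i$ modulo $\widehat\Gamma^{\,n}$. Since $\Gamma\cap L^{\times n}=\Gamma^n$, we have $b_i^{m\cdot r!}\notin L^{\times n}$.

Put $L'=L(\mu_n)$. The kernel of $L^\times/L^{\times n}\to L'^\times/L'^{\times n}$ is $H^1(\operatorname{Gal}(L'/L),\mu_n)$. This group is killed by $n$. By Sah's lemma, it is also killed by $c-1$ whenever $\zeta\mapsto\zeta^c$ belongs to the abelian group $\operatorname{Gal}(L'/L)$. The greatest common divisor of these integers is $|\mu_n(L)|$, which divides $m$. Hence $b_i^{r!}\notin L'^{\times n}$, so $b_i$ has order greater than $r$ in $L'^\times/L'^{\times n}$.

Let $H=\operatorname{Gal}\bigl(L'(b_1^{1/n},\dots,b_r^{1/n})/L'\bigr)$. The kernels of the $r$ Kummer characters of the $b_i$ each have index greater than $r$, so they do not cover $H$. By Chebotarev's theorem, there are infinitely many places of $L'$ at which no $b_i$ is an $n$-th power.

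On the other hand, for $w\notin S'$ the map $\widehat\Gamma\to\mathcal O_w^\times$ sends $\tau$ to $t_w$. So $t_w=z_i$ implies that $b_i$ is an $n$-th power in $L_w$. For almost every $w$ this holds for some $i$, a contradiction. ∎

**Corollary 2.4.** *Suppose that $X_L$ is a locally closed subscheme of $\mathbf G_{m,L}^n$ for some finite extension $L/k$. Then every $x\in X(\mathbf A_k^S)^{\rm div}$ with finite support lies in $X(k)$.*

*Proof.* Enlarge $L$ so that it is Galois over $k$ and splits the support of $x$. Apply Lemma 2.3 to each coordinate. It shows that the image of $x$ in $X(\mathbf A_L^S)$ lies in $X(L)$. This image is Galois invariant, so it lies in $X(k)$. ∎

## 3. Traces and finite support

Let $F\subset k\subset\bar F$, and let $\sigma$ run over the $F$-embeddings $k\to\bar F$. Let $G$ be a commutative algebraic group over $F$, written additively, and let $f\colon X\to G_k$ be a morphism. Put $X^\sigma=X\times_{k,\sigma}\bar F$ and define
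$$\Phi_f\colon\prod_\sigma X^\sigma\longrightarrow G_{\bar F},\qquad (y_\sigma)\longmapsto\sum_\sigma f^\sigma(y_\sigma).$$

**Lemma 3.1.** *Let $x\in X(\mathbf A_k^S)$ and $c\in G(F)$. Suppose that $\Phi_f^{-1}(c)$ is finite, and that*
$$\sum_{v\mid u}\operatorname{Tr}_{k_v/F_u}f(x_v)=c \tag{1}$$
*for almost all places $u$ of $F$. Then $x$ has finite support.*

*Proof.* Project $\Phi_f^{-1}(c)$ to the factor indexed by the inclusion $k\subset\bar F$, and then to $X$. The image is a finite set $Z$ of closed points.

Let $u$ satisfy (1), and let $v\mid u$. Choose an $F$-embedding $\iota\colon\bar F\to\overline{F_u}$ that induces $v$ on $k$. The embeddings $\iota\sigma$ correspond bijectively to the $F_u$-algebra homomorphisms
$$k\otimes_FF_u=\prod_{v'\mid u}k_{v'}\longrightarrow\overline{F_u}.$$
Applying these homomorphisms to $(x_{v'})_{v'\mid u}$ gives points $y_\sigma\in X^\sigma(\overline{F_u})$. Equation (1) says that $\Phi_f((y_\sigma))=c$. The component indexed by the inclusion comes from $x_v$, so $x_v\in Z(k_v)$. ∎

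## 4. Proof of Theorem B

### 4.1. All finite places

**Proposition 4.1.** *Let $F\subset k$ be $\mathbf Q$ or an imaginary quadratic field, and put $d=[k:F]$. Let $Y$ be a projective $k$-variety, and let $s_1,\dots,s_n$ be sections of an ample line bundle $\mathcal L$ on $Y$. Suppose that fewer than $n/d$ of them vanish at each geometric point. Let $X\subset Y$ be the locus where none vanishes. Then every $x\in X(\mathbf A_k^{S_\infty})^{\rm div}$ has finite support.*

*Proof.* Put $f=(s_1/s_n,\dots,s_{n-1}/s_n)\colon X\to\mathbf G_m^{n-1}$. The coordinates of $\mathrm N_{k/F}f(x)$ lie in $\mathcal D_F^{S_\infty}$. Since $\mathcal O_F^\times$ is finite, this group is $F^\times$ by Lemma 2.1. So (1) holds for some $c$, and it remains to show that $\Phi_f$ has finite fibres.

On $\prod_\sigma Y^\sigma$, consider the $n$ sections $\boxtimes_\sigma s_i^\sigma$ of the ample bundle $\boxtimes_\sigma\mathcal L^\sigma$. At any point $(y_\sigma)$, each of the $d$ components makes fewer than $n/d$ of these sections vanish. Hence they have no common zero, and they define a morphism to $\mathbf P^{n-1}$. This morphism is finite, because it is proper and pulls $\mathcal O(1)$ back to an ample bundle. Its restriction to $\prod_\sigma X^\sigma$ is $\Phi_f$. Lemma 3.1 now applies. ∎

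*Proof of Theorem B(1).* Write $\Pi=\{P_1,\dots,P_n\}$, and choose $F$ as in Proposition 4.1 with $n>d=[k:F]$. Let $e$ be a common multiple of the degrees of the $P_i$. Let $s_i$ be a section of $\mathcal O(e)$ with divisor $(e/\deg P_i)P_i$. At most one $s_i$ vanishes at any point, so Proposition 4.1 applies. Since $n\ge2$, the curve $U$ embeds in $\mathbf G_m$ over a finite extension. By Corollary 2.4, $U$ is $S_\infty$-rigid. ∎

The same proof applies to the complement of more than $N[k:\mathbf Q]$ hyperplanes in general position in $\mathbf P^N_k$.

### 4.2. Omitting finitely many places

*Proof of Theorem B(2).* Rigidity passes to open subsets, so we may assume that $\Pi$ is exactly the stated zero set. Let $S_F$ be the set of places of $F$ below $S$. Put $E=F(\delta)$, where $\delta^2=\Delta$, and denote the conjugation of $E/F$ by $b\mapsto b^*$. Let $T$ be the norm one torus of $E/F$, and put $L=k\otimes_FE$.

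For each integer $a$ with $|a|<d$, the function
$$f_a=\frac{t-a-\delta}{t-a+\delta}\in\mathcal O(U_L)^\times$$
satisfies $f_af_a^*=1$. It therefore defines a morphism $U\to T_k$. Let $x\in U(\mathbf A_k^S)^{\rm div}$. We apply Lemma 3.1 to $f=(f_a^2)_a\colon U\to T_k^{2d-1}$.

*Step 1: the trace is rational.* Discard the components of $x$ above $S_F$. The trace of $f_a(x)$ in $T$ is the idele
$$c_a=\mathrm N_{L/E}f_a(x)\in\mathcal D_E^{S_F},$$
and $c_ac_a^*=1$. By Lemma 2.1, $c_a=b\varepsilon$, where $b\in E^\times$ and $\varepsilon$ lies in the closure of $\mathcal O_{E,S_F}^\times$.

No place of $S_F$ splits in $E$. So for $\eta\in\mathcal O_{E,S_F}^\times$, the quotient $\eta/\eta^*$ has absolute value $1$ at every place. It therefore belongs to the finite group $\mu(E)$. By continuity, $\varepsilon/\varepsilon^*\in\mu(E)$. Hence
$$c_a^2=c_a/c_a^*=(b/b^*)(\varepsilon/\varepsilon^*)\in T(F),$$
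which gives (1).

*Step 2: $\Phi_f$ has finite fibres.* The curve $U$ and the maps $f_a$ are defined over $F$. Identify $T_{\bar F}$ with $\mathbf G_m$ by choosing $\delta\in\bar F$. Since squaring is finite, it suffices to show that the values $\prod_jf_a(y_j)$, for $|a|<d$, determine a tuple $(y_1,\dots,y_d)\in U(\bar F)^d$ up to permutation.

Put $P(z)=\prod_{j:\,y_j\ne\infty}(y_j-z)$. Since $f_a(\infty)=1$, we have
$$\prod_jf_a(y_j)=\frac{P(a+\delta)}{P(a-\delta)}.$$
Suppose that two tuples, with polynomials $P_1$ and $P_2$, give the same values. Then
$$R(z)=P_1(z+\delta)P_2(z-\delta)-P_1(z-\delta)P_2(z+\delta)$$
vanishes at $2d-1$ integers.

The polynomial $P_1(z_1)P_2(z_2)-P_1(z_2)P_2(z_1)$ is $z_1-z_2$ times a polynomial of degree at most $d-1$ in each variable. Substituting $z_1=z+\delta$ and $z_2=z-\delta$ gives $\deg R\le2d-2$. Thus $R=0$.

So the rational function $P_1/P_2$ is invariant under translation by $2\delta$. In characteristic zero, this forces it to be constant. The two tuples therefore agree up to permutation.

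By Lemma 3.1, $x$ has finite support. Corollary 2.4, applied with the original set $S$, gives $x\in U(k)$. ∎

## 5. Proof of Theorem A

The reduction to $\mathbf P^1$ in part 1 is an explicit version of [CS, §4].

Let $d\ge[k:\mathbf Q]$. Let $\Delta$ be a negative squarefree integer divisible by every prime below a finite place of $S$. Let $U\subset\mathbf P^1_k$ be the complement of the points $a\pm\sqrt\Delta$, for integers $|a|<d$. By §4.2 with $F=\mathbf Q$, the curve $U$ is $S$-rigid.

*Part 1.* We may assume that $X$ is closed in affine $r$-space. For $0\le j\le r$, let $U_j$ be the translate of $U$ by $2dj$, and put
$$X_j=X\cap(U_j)^r\subset(\mathbf P^1)^r.$$
Each $X_j$ is a principal affine open subset of $X$. It is $S$-rigid because it is locally closed in $(U_j)^r$.

The complements of the $r+1$ curves $U_j$ are pairwise disjoint. The $r$ coordinates of a geometric point of $X$ must therefore all avoid one of these complements. So the $X_j$ cover $X$.

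*Part 2.* Let $X$ be locally closed in $\mathbf P^N$. Choose a finite extension $k_1/k$ over which every irreducible component of $X$ has a point. Choose an extension $k(\theta)/k$ of prime degree greater than both $N$ and $[k_1:k]$. It is linearly disjoint from $k_1$, so the form
$$h=\mathrm N_{k(\theta)/k}(z_0+\theta z_1+\dots+\theta^Nz_N)$$
has no zero in $\mathbf P^N(k_1)$.

Embed the affine variety $\{h\ne0\}$ in some affine $r$-space. Choose $\Delta$ above to be divisible also by a prime unramified in $k_1$. Then $\sqrt\Delta\notin k_1$, so $U(k_1)=\mathbf P^1(k_1)$. The open subset
$$W=X\cap\{h\ne0\}\cap U^r$$
is $S$-rigid and satisfies $W(k_1)=X(k_1)$. Hence $W$ is dense in $X$ and $W(k)=X(k)$. ∎

**Remark.** The cover in part 1 works simultaneously over all extensions $k'/k$ with $[k':\mathbf Q]\le d$.

## 6. Galois sections

Let $X$ be a hyperbolic curve over $k$, and let $s$ be a section of $\pi_1(X)\to\operatorname{Gal}_k$. We use the terminology of [Sti, §2].

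- $s$ is *cuspidal* if it factors through a decomposition group of a rational point at infinity.
- $s$ is *Selmer* if each of its localizations is cuspidal or comes from a point of $X(k_v)$. It then defines an adelic point $x(s)$ of the smooth completion of $X$.
- $s$ is *adelic* if it is Selmer and $x(s)\in X(\mathbf A_k)_\bullet$.
- $s$ is *birationally adelic* if it lifts to a section of $\operatorname{Gal}_{k(X)}\to\operatorname{Gal}_k$ that induces an adelic or cuspidal section on every dense open subset of $X$.

We need three known facts.

**(S1)** If $s$ is adelic, then it is non-cuspidal, and $x(s)$ survives every $X$-torsor under a finite group [Sti, §2.2 and §3].

**(S2)** Let $s$ be a non-cuspidal Selmer section whose local points at the finite places lie in one finite subscheme. Then $s$ comes from $X(k)$ [Sti, §3].

**(S3)** A section that lifts to $\operatorname{Gal}_{k(X)}$ is Selmer. This is due to Koenigsmann; see [Sti, Proposition 1].

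*Proof of Theorem C.* Let $U=\mathbf P^1\smallsetminus\{1,\dots,d,\infty\}$, where $d=[k:\mathbf Q]$. Choose a dense open subset $V\subset X$ with a non-constant morphism $g\colon V\to U$. The birational lift of $s$ induces a section $s_V$ for $V$, which is cuspidal or adelic.

Suppose that $s_V$ is cuspidal, centred at a rational point $a$. Since $s$ is not cuspidal, $a$ lies in $X(k)$, and $s$ is the section of $a$.

Suppose that $s_V$ is adelic. By (S1) and Theorem B(1), the finite part of $g(x(s_V))$ is a point of $U(k)$. So the local points of $s_V$ at the finite places lie in a single fibre of $g$. By (S2), $s_V$ comes from $V(k)$, and so $s$ comes from $X(k)$. ∎

## 7. Projective curves

We use the following theorem of Stoll [Sto, Theorem 8.2]. Let $C'$ be a nice $k$-curve of positive genus, and let $Z\subset C'$ be a finite subscheme. If $x\in C'(\mathbf A_k)^{\text{f-ab}}_\bullet$ has $x_v\in Z(k_v)$ for a set of places of density one, then $x\in Z(k)$.

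**Proposition 7.1.** *Let $A/\mathbf Q$ be an abelian variety with finite Mordell–Weil and Tate–Shafarevich groups. Let $C\subset A$ be a nice curve such that the addition map $C^d\to A$ has finite fibres. Let $[k:\mathbf Q]\le d$, and let $C'$ be a nice $k$-curve with a non-constant morphism to $C_k$. Then $C'(\mathbf A_k)^{\text{f-ab}}_\bullet=C'(k)$.*

*Proof.* Let $h\colon C'\to A_k$ be the composite morphism, and let $x\in C'(\mathbf A_k)^{\text{f-ab}}$. For each place $p$ of $\mathbf Q$, put
$$c_p=\sum_{v\mid p}\operatorname{Tr}_{k_v/\mathbf Q_p}h(x_v)\in A(\mathbf Q_p).$$

For every $n\ge1$, the point $x$ survives the pullback of $[n]\colon A\to A$. So some $\xi_n\in H^1(k,A[n])$ localizes at each $v$ to the Kummer class of $h(x_v)$. Its corestriction to $\mathbf Q$ localizes at each $p$ to the Kummer class of $c_p$. This corestriction therefore lies in the $n$-Selmer group of $A/\mathbf Q$.

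Let $m$ be the product of the orders of the Mordell–Weil and Tate–Shafarevich groups of $A$. It kills all these Selmer groups, so $mc_p\in nA(\mathbf Q_p)$ for every $n$. For finite $p$, the group $A(\mathbf Q_p)$ is profinite, and hence $mc_p=0$.

The addition map $C^{[k:\mathbf Q]}\to A$ also has finite fibres, as one sees by fixing the remaining coordinates of $C^d$. So $\Phi_{mh}$ has finite fibres. Lemma 3.1, with $c=0$, shows that $x$ has finite support. Stoll's theorem completes the proof. ∎

For example, the hypothesis on the addition map holds for a curve of geometric gonality greater than $d$ embedded in its Jacobian. The next lemma provides examples for every $d$.

**Lemma 7.2.** *Let $A/\mathbf Q$ be an abelian variety of dimension $n\ge2d$. There is a nice curve $C\subset A$ of genus at least $2$, passing through $0$, such that $C^d\to A$ has finite fibres.*

*Proof.* Let $\mathcal L$ be the $(2d+1)$-st power of a very ample line bundle. The values and first derivatives of its sections can be prescribed arbitrarily at any $d+1$ distinct geometric points. Let $\mathcal P$ be the affine space of $(n-1)$-tuples of sections of $\mathcal L$ that vanish at $0$. For $s\in\mathcal P$, let $C_s$ be the zero scheme of $s$.

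For general $s$, the scheme $C_s$ is a smooth curve. Indeed, transversality at $0$ is a non-empty open condition. At a given $y\ne0$, vanishing without transversality has codimension $(n-1)+2>\dim A$ in $\mathcal P$.

Identify all tangent spaces of $A$ with $\operatorname{Lie}A$ by translation. Let $2\le e\le d$, and fix distinct non-zero points $y_1,\dots,y_e$. Linearly dependent $e$-tuples of lines have codimension $n-e+1$ in $(\mathbf P^{n-1})^e$. So the $s$ that vanish transversally at all the $y_j$, with linearly dependent tangent lines, form a subset of $\mathcal P$ of codimension
$$e(n-1)+(n-e+1)=en+(n-2e+1)>\dim A^e.$$
Hence, for general $s$, the tangent lines at any $e\le d$ distinct non-zero points of $C_s$ are linearly independent.

Since $\mathcal P(\mathbf Q)$ is Zariski dense, we can choose such an $s$ over $\mathbf Q$. Put $C=C_s$. As a complete intersection of ample divisors, $C$ is geometrically connected. Its canonical bundle $\mathcal L^{n-1}|_C$ is ample, so its genus is at least $2$.

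Suppose that a fibre of $C^d\to A$ contains a curve. We then have a smooth connected curve $Y$ over $\overline{\mathbf Q}$ and $d$ morphisms $Y\to C$, not all constant, whose sum is constant. Discard the constant morphisms and collect the equal ones. This gives distinct non-constant morphisms $\pi_1,\dots,\pi_e$, with $1\le e\le d$, and positive integers $m_j$, such that $\sum_jm_j\pi_j$ is constant.

At a general point of $Y$, the values of the $\pi_j$ are distinct and non-zero, and their derivatives do not vanish. The relation $\sum_jm_j\,d\pi_j=0$ then contradicts the independence of the tangent lines. ∎

*Proof of Theorem D.* The elliptic curve $X_0(11)$ has finite Mordell–Weil and Tate–Shafarevich groups over $\mathbf Q$, by Kolyvagin's theorem [Ko]. Apply Lemma 7.2 to $A=X_0(11)^{2d}$. Proposition 7.1 gives part 1. On a projective curve every Selmer section is adelic, so part 2 follows from part 1, (S1) and (S2).

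For part 3, let $s$ be a section of $\operatorname{Gal}_{k(C')}\to\operatorname{Gal}_k$. We must show that its image lies in a decomposition group of a rational point. We use the standard limit argument; compare [Sti, §2.1].

The open subgroups containing $s(\operatorname{Gal}_k)$ correspond to a cofiltered system of nice $k$-curves $C''$ finite over $C'$. By (S3), each $C''$ has a Selmer section. Part 2 applies to $C''$, so $C''(k)$ is non-empty. It is finite by Faltings' theorem. Hence $\varprojlim C''(k)\ne\emptyset$.

An element of this limit is a place, with residue field $k$, of the fixed field of $s(\operatorname{Gal}_k)$. A decomposition group of this place is a subgroup of $s(\operatorname{Gal}_k)$ that surjects onto $\operatorname{Gal}_k$, so it equals $s(\operatorname{Gal}_k)$. Thus $s(\operatorname{Gal}_k)$ lies in a decomposition group of a point of $C'(k)$. ∎

## References

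Where an arXiv number is given, statement numbers refer to the arXiv version.

[B+] F. Balestrieri, A. Greven, R. Newton, S. Sankar, K. Santicola, M. Trip, *Refined obstructions to local-global principles for 0-cycles*, arXiv:2605.08972.

[CS] D. Corwin, T. Schlank, *Brauer and étale homotopy obstructions to rational points on open covers*, arXiv:2006.11699.

[GL] F. Gambardella, Nguyễn Mạnh Linh, *Iterated toric descent obstruction and homogeneous spaces over geometric global fields*, arXiv:2610.41573.

[HV] D. Harari, J. F. Voloch, *The Brauer–Manin obstruction for integral points on curves*, Math. Proc. Cambridge Philos. Soc. 149 (2010).

[Ho] Y. Hoshi, *Conditional results on the birational section conjecture over small number fields*, in *Automorphic Forms and Galois Representations*, vol. 2, Cambridge University Press, 2014.

[Ka] S. Kamienny, *Torsion points on elliptic curves and $q$-coefficients of modular forms*, Invent. Math. 109 (1992).

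[Ko] V. A. Kolyvagin, *Finiteness of E(Q) and Ш(E,Q) for a subclass of Weil curves*, Izv. Akad. Nauk SSSR Ser. Mat. 52 (1988).

[Le] A. Levin, *Variations on a theme of Runge: effective determination of integral points on certain varieties*, J. Théor. Nombres Bordeaux 20 (2008).

[LX] Q. Liu, F. Xu, *Very strong approximation for certain algebraic varieties*, Math. Ann. 363 (2015); arXiv:1405.1988.

[O] OpenAI, *The p-adic section conjecture*, preprint, September 2026, github.com/openai/math.

[P] B. Poonen, *Insufficiency of the Brauer–Manin obstruction applied to étale covers*, Ann. of Math. 171 (2010).

[Ste] B. Steklov, *A $\mathrm{GL}_2$-characterization of the birational section conjecture over $\mathbb Q$*, arXiv:2612.15698.

[Sti] J. Stix, *On the birational section conjecture with local conditions*, Invent. Math. 199 (2015); arXiv:1203.3236.

[Sto] M. Stoll, *Finite descent obstructions and rational points on curves*, Algebra Number Theory 1 (2007); arXiv:math/0606465.
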